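\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defn}[prop]{Definition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}

\title{Stable weights and optimal destabilisers on toric surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, in closed form, all the stable and semistable weights of every convex quadrilateral. We then describe Sz\'ekelyhidi's optimal destabiliser for an arbitrary weighted polygon. It cuts the polygon into finitely many pieces, each of which is either semistable or a quadrilateral on which the destabiliser is ruled, real analytic and nowhere affine. Pieces of the second kind occur for smooth toric surfaces. The optimal destabiliser is therefore not piecewise linear in general, and Donaldson's splitting conjecture is false in its Harder--Narasimhan form.
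\end{abstract}

\section{Introduction}

On a toric surface, the stability condition governing extremal K\"ahler metrics is an inequality for convex functions on the moment polygon $P$, see \cite{Don02}. It involves a measure $\sigma$ on $\partial P$, given by a non-negative weight on each edge. Positive weights record cone angles, and zero weights correspond to divisors that have been removed. In this article we ask which weights are stable, and what structure $P$ acquires when they are not.

For quadrilaterals, Legendre \cite{Leg11} and Apostolov--Calderbank--Gauduchon \cite{ACG15} reduced stability to the positivity of two polynomials, obtained after solving for a coordinate system adapted to the weights. Sektnan \cite[Thm.~1.1]{Sek18} used this to find the stable weights that vanish on two edges, and this was applied to Hirzebruch surfaces in \cite{AAS21}. Those weights make up the six edges of the $3$-simplex of normalised weights. Our first result covers the whole simplex.

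Let $Q$ be a convex quadrilateral of area $V$ with vertices $v_1,\dots,v_4$ in cyclic order, indices being read modulo $4$. Let $m_i\geq 0$ be the $\sigma$-mass of the edge $E_i=[v_i,v_{i+1}]$, and let $\tau_i$ be twice the area of the triangle $v_{i-1}v_iv_{i+1}$. The values $z_i$ of the extremal affine function at the vertices are the unique solution of
\begin{equation}\label{system}
\tau_iz_i+V(z_{i-1}+z_{i+1})=6(m_{i-1}+m_i),\qquad i=1,\dots,4,
\end{equation}
see lemma \ref{zlem}. Put $D_i=z_i+z_{i+2}$ and
\[
N_i=m_i(z_{i+2}+z_{i+3})+m_{i+2}(z_i+z_{i+1})+\frac V6(z_{i+3}-z_i)(z_{i+2}-z_{i+1}).
\]

\begin{thm}\label{quadthm}
A weighted quadrilateral is semistable if and only if $D_1>0$, $D_2>0$ and
\begin{equation}\label{criterion}
N_i+2\sqrt{m_im_{i+2}D_1D_2}\geq 0,\qquad i=1,2.
\end{equation}
It is stable if and only if, in addition, \eqref{criterion} is strict for each $i$ such that $m_i$ and $m_{i+2}$ are both positive or both zero.
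\end{thm}

The last sentence accounts for the different behaviour of adjacent and opposite edges in Sektnan's theorem. For instance, if $m_2=m_4=0$ and $E_1,E_3$ are not parallel, the semistable weights turn out to be given by
\begin{equation}\label{interval}
\frac{\tau_3\tau_4}{2V^2}\leq\frac{m_3}{m_1}\leq\frac{2V^2}{\tau_1\tau_2}.
\end{equation}
We call a weighted quadrilateral a \emph{band} if $m_2=m_4=0$, the edges $E_1,E_3$ are not parallel, and $m_3/m_1\in[0,\infty]$ violates \eqref{interval}.

Donaldson \cite[Sect.~7.2]{Don02} conjectured that an unstable polygon splits into semistable pieces, with weight zero on the cuts. Sz\'ekelyhidi \cite{Sze08} attached to $(P,\sigma)$ a concave function $\Theta$, the \emph{optimal density}, whose negative is the optimal destabiliser up to an affine function. He showed that if $\Theta$ is piecewise linear, then its domains of linearity give such a splitting. It is the analogue of the Harder--Narasimhan filtration, being the only splitting, up to subdivision, whose extremal affine functions form a concave function. For positive weights $\Theta$ is bounded by work of Li--Lian--Sheng \cite{LLS23}, and Lipschitz by work of Li--Sheng--Yao \cite{LSY26}. Whether it is always piecewise linear was left open in \cite{Sze08}, and is recorded as unknown in \cite{LSY26}. We show that bands are exactly what is missing from this picture.

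\begin{thm}\label{structurethm}
Let $(P,\sigma)$ be any weighted polygon. Finitely many non-crossing chords, at most two of which join any given pair of edges, cut $P$ into pieces of the following two kinds.
\begin{itemize}
\item Semistable polygons. On such a piece, $\Theta$ is the extremal affine function of the piece.
\item Bands. In the interior of a band, $\Theta$ is real analytic and is not affine on any open set. It is affine along the leaves of a foliation by segments joining $E_1$ to $E_3$. The leaves, and the values of $\Theta$ on them, satisfy the system \eqref{ode}.
\end{itemize}
If $(P,\sigma)$ is itself a band, then it is the only piece.
\end{thm}

\begin{thm}\label{counterthm}
There are smooth polarised toric surfaces, with their canonical boundary measure, whose optimal density is not piecewise linear. Their polygons have no finite subdivision into semistable polygons whose extremal affine functions form a concave function. The same holds for a non-empty open set of positive weights on every quadrilateral that is not a parallelogram.
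\end{thm}

Without the concavity requirement a splitting exists trivially, since every weighted triangle is semistable. Products with $\mathbb{CP}^1$ give optimal densities that are not piecewise linear in all higher dimensions. Our smooth examples are obtained by approximation, and we give no bound on their Picard number. Tian--Zhang \cite{TZ26} recently found a semistable toric surface whose Donaldson--Futaki functional vanishes on a smooth non-affine convex function. That is a different phenomenon, as $\Theta$ is affine in the semistable case.

The article is organised as follows. Section \ref{background} contains definitions and some convex analysis. In section \ref{formal} we put the formal solution of \cite{ACG15} in closed form, and in section \ref{stable} we deduce theorem \ref{quadthm}. In section \ref{density} we show that the graph of $\Theta$ has no extreme points over the interior of $P$. Section \ref{unstable} combines this with theorem \ref{quadthm} to prove theorem \ref{structurethm}, and section \ref{conjecture} proves theorem \ref{counterthm}.

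\section{Background}\label{background}

\subsection{Weighted stability}
Polygons are compact and convex, with non-empty interior $P^\circ$. We write $\lambda$ for Lebesgue measure and $|P|=\lambda(P)$. A \emph{chord} is the intersection of $P$ with a line meeting $P^\circ$. A \emph{weighted polygon} is a polygon with a non-zero measure $\sigma$ on $\partial P$ that is a non-negative constant multiple of length on each edge. The canonical measure of a Delzant polygon gives each edge its lattice length. For bounded functions $h$ and $f$, set
\[
\cL_h(f)=\int_{\partial P}f\,d\sigma-\int_Phf\,d\lambda .
\]
The \emph{extremal affine function} $\zeta$ is the unique affine function such that $\cL=\cL_\zeta$ vanishes on all affine functions.

\begin{defn}
$(P,\sigma)$ is \emph{semistable} if $\cL(f)\geq0$ for every piecewise linear convex $f$, and \emph{stable} if moreover equality holds only for affine $f$.
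\end{defn}

A polygon $K\subseteq P$ always carries the measure $\sigma|_K$, and $\zeta_K$ denotes its extremal affine function. We say that $K$ is \emph{balanced} for $h$ if $\cL_h(\one_K\ell)=0$ for all affine $\ell$. This means that $\zeta_K$ is the $L^2(K)$-projection of $h$ to the affine functions.

\begin{lem}\label{balancedlem}
Let $(P,\sigma)$ be semistable and let $\ell$ be an affine function whose zero set is a chord. If $\cL(\max\{0,\ell\})=0$, then both sides of the chord are balanced for $\zeta$.
\end{lem}
\begin{proof}
For affine $\ell'$, the function $\varepsilon\mapsto\cL(\max\{0,\ell+\varepsilon\ell'\})$ has a minimum at $0$. Its derivative there is $\cL(\one_{\{\ell>0\}}\ell')$.
\end{proof}

\begin{lem}\label{trianglelem}
Every weighted triangle $U$ is semistable. If $\sigma$ is supported on one edge $E$, then $\zeta$ equals $u=3\sigma(E)/|U|$ along $E$ and $-u$ at the opposite vertex $o$. In this case both sides of any chord through $o$ are balanced for $\zeta$.
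\end{lem}
\begin{proof}
As $\cL$ is linear in $\sigma$, we may assume that $\sigma$ is supported on $E$. Write points of $U$ as $o+t(e-o)$ with $e\in E$, so that $d\lambda=2|U|\,t\,dt\,d\sigma(e)/\sigma(E)$. Apply the identity
\[
g(1)-\int_0^16t(2t-1)g(t)\,dt=\int_0^1t^3(1-t)g''(t)\,dt
\]
to $g(t)=f(o+t(e-o))$ and integrate over $e$. This gives $\zeta=u(2t-1)$ and all the claims.
\end{proof}

\subsection{Concave functions}
Let $h$ be continuous and concave on $P$. A \emph{supporting function} at $x\in P^\circ$ is an affine function $\ell\geq h$ with $\ell(x)=h(x)$. Its \emph{contact set} is $K_\ell=\{\ell=h\}$. If $h$ is differentiable at $x$, we write $\ell_x$ and $K_x$ for the unique such function and its contact set. A point $v\in P^\circ$ is \emph{exposed} if $\{v\}$ is a contact set. We use the following facts, the first of which is elementary.
\begin{itemize}
\item[(C1)] If $h$ is affine on a segment whose relative interior meets $K_\ell$, then the segment lies in $K_\ell$.
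\item[(C2)] Every supporting function at $x$ is a convex combination of limits $\lim\ell_{x_k}$ with $x_k\to x$, see \cite[Thm.~25.6]{Roc70}.
\item[(C3)] An extreme point of a contact set that lies in $P^\circ$ is a limit of exposed points. This is Straszewicz's theorem \cite[Thm.~18.6]{Roc70}, applied to the region under the graph.
\end{itemize}
We also have
\begin{equation}\label{supbound}
\max_Ph\leq8|P|^{-1/2}\|h\|_{L^2}.
\end{equation}
Indeed, with $c=(2/|P|)^{1/2}\|h\|_{L^2}$, the set $\{h\geq-c\}$ has area at least $|P|/2$. Shrinking it by a factor $2$ towards a maximum point gives a set of area at least $|P|/8$ on which $h\geq(\max h-c)/2$. Hence $\max h\leq5c$.

\begin{lem}\label{compactlem}
Suppose $P_n\to P$ in the Hausdorff sense and $\sigma_n\to\sigma$ weakly. Let $h_n$ be uniformly bounded continuous concave functions on $P_n$. Then a subsequence converges locally uniformly on $P^\circ$ to a continuous concave function $h$ on $P$. Along it, $\limsup h_n(x_n)\leq h(x)$ whenever $x_n\in P_n$ tend to $x$, and $\limsup\int h_n\,d\sigma_n\leq\int h\,d\sigma$.
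\end{lem}
\begin{proof}
The convergence, and the continuous extension to $\partial P$, are \cite[Thms.~10.9 and 10.3]{Roc70}. For $o\in P^\circ$ and $0<t<1$, concavity gives
\[
(1-t)\limsup h_n(x_n)\leq h((1-t)x+to)-th(o).
\]
Let $t\to0$. Extending $h$ continuously to the plane, we deduce by compactness that $\limsup\max_{P_n}(h_n-h)\leq0$, and the last claim follows.
\end{proof}

\subsection{Optimal densities}
\begin{defn}[\cite{Sze08}]
An \emph{optimal density} for $(P,\sigma)$ is a continuous concave function $\Theta$ such that $\cL_\Theta(\Theta)=0$ and $\cL_\Theta(f)\geq0$ for all continuous convex $f$.
\end{defn}

There is at most one. If $\Theta_1,\Theta_2$ are two, then $\cL_{\Theta_1}(-\Theta_2)\geq0$ gives $\int\Theta_1\Theta_2\,d\lambda\geq\int\Theta_2\,d\sigma=\|\Theta_2\|^2_{L^2}$. Adding the symmetric inequality gives $\|\Theta_1-\Theta_2\|_{L^2}^2\leq0$. Sz\'ekelyhidi allows convex functions that are only lower semicontinuous, but these are increasing limits of continuous ones, so the same argument identifies $\Theta$ with his function. Note that $(P,\sigma)$ is semistable if and only if $\Theta$ is affine, and then $\Theta=\zeta$.

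Since $\int\Theta\,d\lambda=\sigma(\partial P)>0$ and $\Theta$ is concave, $\Theta$ \emph{does not vanish on any open set}.

\section{Formal solutions for quadrilaterals}\label{formal}

We use the notation of the introduction, with the vertices ordered anticlockwise. Note that $\tau_i+\tau_{i+2}=2V$, and write $M_i=6(m_{i-1}+m_i)$. Let $h_i$ be the convex function with crease $[v_{i-1},v_{i+1}]$ that equals $1$ at $v_i$ and $0$ at the other vertices.

\begin{lem}\label{zlem}
The system \eqref{system} has the unique solution $z_i=\zeta(v_i)$, and $24\cL(h_i)=\tau_{i+2}D_{i+1}$.
\end{lem}
\begin{proof}
The system implies
\begin{equation}\label{Deqn}
\tau_i\tau_{i+2}D_i+2V^2D_{i+1}=\tau_{i+2}M_i+\tau_iM_{i+2},\qquad i=1,2.
\end{equation}
As $\tau_i\tau_{i+2}\leq V^2$, this determines the $D_i$, and then $z_i=(M_i-VD_{i+1})/\tau_i$. So the system is non-singular. The relation $M_1+M_3=M_2+M_4$ gives $\tau_3z_1+\tau_1z_3=\tau_4z_2+\tau_2z_4$. This says that the two linear interpolations agree where the diagonals meet, so the $z_i$ are the values of an affine function $\zeta'$. Integrating over the triangle at $v_i$,
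\[
24\cL_{\zeta'}(h_i)=2M_i-\tau_i(2z_i+D_{i+1})=\tau_{i+2}D_{i+1}.
\]
Hence $\cL_{\zeta'}$ vanishes on $\tau_ih_i-\tau_{i+2}h_{i+2}$, which is an affine function vanishing on a diagonal. Also $6\int\zeta'\,d\lambda=\tau_1(z_1+D_2)+\tau_3(z_3+D_2)=M_1+M_3=6\sigma(\partial Q)$. Thus $\cL_{\zeta'}$ vanishes on a basis of the affine functions.
\end{proof}

\begin{lem}\label{idlem}
We have $N_1+N_2=\frac12VD_1D_2$ and
\[
\tau_1D_1-\tau_2D_2=2V(z_3-z_4)+12(m_4-m_2).
\]
\end{lem}
\begin{proof}
By definition $6(N_1+N_2)=\sum_iz_{i+2}M_i+V(D_1D_2-2z_1z_3-2z_2z_4)$. By \eqref{system} the sum equals $2V(z_1z_3+z_2z_4+D_1D_2)$. For the second identity, add the equations \eqref{system} with signs $+,-,-,+$ to get $\tau_1z_1-\tau_2z_2-\tau_3z_3+\tau_4z_4=12(m_4-m_2)$, and use $\tau_i+\tau_{i+2}=2V$.
\end{proof}

The coordinates and the separation of variables below are those of \cite{ACG15}, in a different normalisation. What we add is the closed form of the coefficients, which we verify directly. Assume $D_1,D_2>0$, and put
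\[
q_1=q_3=\sqrt{D_2},\qquad q_2=q_4=\sqrt{D_1},\qquad\kappa=\sqrt{D_1D_2}.
\]
On $[0,1]^2$ let $e_1=(1-x)(1-y)$, $e_2=x(1-y)$, $e_3=xy$, $e_4=(1-x)y$, and
\[
q=\sum q_ie_i,\qquad\mu=q^{-1}\sum q_ie_iv_i .
\]
The map $\mu$ is a bijection onto $Q$ taking coordinate lines to segments. Its Jacobian is $j/q^3$, where $j=\det(W,W_x,W_y)$ and $W=(q,q\mu)$. The function $j$ is affine in each variable, and evaluating at the corners gives $j=\sum\tau_iD_iq_ie_i$.

For a function $f$ on $Q$, put $\hat f=q\cdot(f\circ\mu)$. If $f$ is convex, respectively affine, then so is $\hat f$ in each variable separately. Define
\begin{align*}
A(x)&=x(1-x)\big(\kappa m_4(1-x)^2+N_2x(1-x)+\kappa m_2x^2\big),\\
B(y)&=y(1-y)\big(\kappa m_1(1-y)^2+N_1y(1-y)+\kappa m_3y^2\big).
\end{align*}

\begin{prop}\label{formalprop}
If $D_1,D_2>0$, then for every piecewise linear convex $f$,
\begin{equation}\label{ibp}
\cL(f)=\iint_{(0,1)^2}\frac{A(x)\hat f_{xx}+B(y)\hat f_{yy}}{q^3}\,dx\,dy,
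\end{equation}
where the second derivatives are measures.
\end{prop}
\begin{proof}
Let $\cT_xA=q^5(Aq^{-3})_{xx}$, and similarly for $y$. Writing $q=\alpha(1-x)+\beta x$ for fixed $y$, we have
\begin{align*}
\cT_x\big(x(1-x)^3\big)&=-6\alpha\beta(1-x)^2+6\beta^2x(1-x),\\
\cT_x\big(x^2(1-x)^2\big)&=2\alpha^2(1-x)^2-8\alpha\beta x(1-x)+2\beta^2x^2,\\
\cT_x\big(x^3(1-x)\big)&=6\alpha^2x(1-x)-6\alpha\beta x^2.
\end{align*}
So $R=\cT_xA+\cT_yB+j\hat\zeta$ has degree at most two in each variable. On the side $x=0$, the measure $\sigma$ pulls back to $m_4q_1q_4q^{-2}dy=A'(0)q^{-2}dy$, and similarly on the other sides. Integrating by parts twice, the right hand side of \eqref{ibp} is therefore
\begin{equation}\label{remainder}
\cL(f)+\iint\hat fRq^{-5}\,dx\,dy .
\end{equation}

Write $R(x,0)=c_0(1-x)^2+c_1x(1-x)+c_2x^2$. The formulae above give
\begin{align*}
c_0/D_2&=2(N_1+N_2)-D_1(M_1-\tau_1z_1),\\
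c_1/\kappa&=6m_4D_1+6m_2D_2-6m_1(D_1+D_2)-8N_2+4N_1+\tau_2z_1D_2+\tau_1z_2D_1.
\end{align*}
The first line vanishes by \eqref{system} and lemma \ref{idlem}. In the second, substitute $4N_1=2VD_1D_2-4N_2$ and $6m_1=\tau_1z_1+VD_2-6m_4=\tau_2z_2+VD_1-6m_2$. It becomes
\[
12(m_4D_1+m_2D_2-N_2)+(z_2-z_1)(\tau_1D_1-\tau_2D_2),
\]
which vanishes by lemma \ref{idlem} and the definition of $N_2$. The construction is invariant under dihedral relabelling of the vertices, so $R$ vanishes on the whole boundary of the square. Thus $R$ is a constant multiple of $x(1-x)y(1-y)$. Taking $f=1$ in \eqref{remainder} shows that the constant is zero.
\end{proof}

\section{The stable region}\label{stable}

\begin{proof}[Proof of theorem \ref{quadthm}]
We first show that semistability forces $D_1,D_2>0$, compare \cite{ACG15,Sek18}. By lemma \ref{zlem} both are non-negative. Suppose $D_2=0$. By lemma \ref{balancedlem}, the triangles $v_4v_1v_2$ and $v_2v_3v_4$ are balanced. Testing the first against the barycentric coordinates of $v_2$ and $v_4$, and using $z_4=-z_2$, gives
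\[
12m_1=\tau_1(z_1+z_2),\qquad12m_4=\tau_1(z_1-z_2).
\]
So $z_1\geq|z_2|$, and likewise $z_3\geq|z_2|$. The value of $\zeta$ where the diagonals meet is a strict convex combination both of $z_1,z_3$ and of $z_2,-z_2$. Hence all the $z_i$ vanish, contradicting $\sigma\neq0$.

Now assume $D_1,D_2>0$. By \eqref{ibp}, $Q$ is semistable if $A,B\geq0$ on $(0,1)$. It is stable if $A,B>0$ there, since $\hat f_{xx}=\hat f_{yy}=0$ makes $f$ smooth, and so affine. Conversely, let $0<x_0<1$ and let $f=\max\{0,\ell\}$ have crease $\mu(\{x=x_0\})$. For one sign of $\ell$ we have $\hat f=\max\{0,x-x_0\}g(y)$ with $g$ affine and positive. So $\cL(f)$ is a positive multiple of $A(x_0)$. The same applies to $B$, and so these conditions are also necessary.

Finally, let $a,c\geq0$. The polynomial $a+Nt+ct^2$ is non-negative on $(0,\infty)$ if and only if $N+2\sqrt{ac}\geq0$. It is then positive there, unless equality holds and $a,c$ are both positive or both zero.
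\end{proof}

The parallel case of the following is due to Sz\'ekelyhidi \cite{Sze08}, and the existence of the interval to Sektnan \cite{Sek18}.

\begin{cor}\label{oppcor}
Suppose $m_2=m_4=0$. If $E_1$ and $E_3$ are parallel, then $Q$ is semistable and not stable. Otherwise $Q$ is semistable if and only if \eqref{interval} holds, and stable if and only if both inequalities are strict.
\end{cor}
\begin{proof}
Write $6(m_1,m_3)=s(2V^2,\tau_3\tau_4)+t(\tau_1\tau_2,2V^2)$. Then $s,t$ are not both non-positive, and \eqref{interval} says that $s,t\geq0$. The solution of \eqref{system} is
\[
z=s(V,V,\tau_4-V,\tau_3-V)+t(\tau_2-V,\tau_1-V,V,V).
\]
Since $\tau_3-\tau_4=\tau_2-\tau_1$, we get
\[
D_1=s\tau_4+t\tau_2,\qquad D_2=s\tau_3+t\tau_1,\qquad6N_2=Vst(\tau_2-\tau_1)^2.
\]
The edges are parallel exactly when $\tau_1=\tau_2$. In that case $N_2=0$, while $D_1=D_2>0$ by \eqref{Deqn} and $N_1>0$ by lemma \ref{idlem}. Otherwise $N_2\geq0$ if and only if $s,t\geq0$. Then $D_1,D_2>0$ and $D_1D_2\geq st(\tau_1\tau_4+\tau_2\tau_3)\geq6N_2/V$, so again $N_1>0$. Apply theorem \ref{quadthm}.
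\end{proof}

\section{The optimal density of a polygon}\label{density}

In this section $(P,\sigma)$ is an arbitrary weighted polygon.

\subsection{Existence}
We give a construction of $\Theta$ that allows zero weights and yields an estimate on each contact set.

\begin{lem}\label{heightlem}
Let $K\subseteq P$ be a polygon balanced for an affine function $h\neq0$. Then there is $w\in K\cap\partial P$ with $h(w)>0$ and $h\geq-h(w)$ on $K$.
\end{lem}
\begin{proof}
We have $\int_Kh\,d\sigma=\int_Kh^2\,d\lambda>0$. So the maximum $M=h(w)$ of $h$ on the support of $\sigma|_K$ is positive. Also
\[
\int_Kh(M-h)\,d\lambda=\int_K(M-h)\,d\sigma\geq0 .
\]
Suppose $\min_Kh<-M$. The density $\omega$ of $h_*(\lambda|_K)$ is concave on $h(K)$, and $\omega(-M)>0$. Hence $\omega(t)-\omega(0)(1+t/M)$ is positive on $[-M,0)$ and negative on $(0,M]$. Since $\int_{-M}^Mt(M-t)(M+t)\,dt=0$, we get $\int_{-M}^Mt(M-t)\omega\,dt<0$. As $t(M-t)<0$ for $|t|>M$, this contradicts the inequality above.
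\end{proof}

\begin{prop}\label{existprop}
The optimal density $\Theta$ exists. If it is differentiable at $x\in P^\circ$, then $K_x$ contains a point $w\in\partial P$ with $\Theta(w)\geq\max\{0,-\Theta(x)\}$. In particular, $\Theta\geq-\max\Theta$.
\end{prop}
\begin{proof}
Let $\Psi(h)=\int h^2\,d\lambda-2\int h\,d\sigma$. This is negative on small positive constants. By \eqref{supbound}, the concave functions with $\Psi\leq0$ are bounded in $L^2$, so they are uniformly bounded above and locally uniformly Lipschitz in $P^\circ$.

We claim that $\Psi$ attains its infimum among the minima of at most $n$ affine functions. Take a minimising sequence $h_k=\min_i\ell_{i,k}$. After passing to a subsequence, each $\ell_{i,k}$ either converges or has coefficients tending to infinity. Discarding those of the second kind does not decrease $h_k$, and for large $k$ does not change it on a given compact subset of $P^\circ$. By Fatou's lemma, the minimum $\Theta_n$ of the remaining limits is a minimiser.

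Write $\Theta_n=\min_i\ell_i$ without redundant terms. Differentiating $\Psi$ with respect to $\ell_i$ shows that the polygon $\{\Theta_n=\ell_i\}$ is balanced for $\ell_i$. No $\ell_i$ is zero, since $\Theta_n\leq0$ would give $\Psi(\Theta_n)\geq0$. By lemma \ref{heightlem}, $\Theta_n\geq-\max\Theta_n$, so the $\Theta_n$ are uniformly bounded. Let $\Theta$ be a limit as in lemma \ref{compactlem}. Then $\Psi(\Theta)\leq\liminf\Psi(\Theta_n)$, so $\Theta$ minimises $\Psi$ among continuous concave functions. The variations $\Theta-\varepsilon f$, with $f$ convex, and $(1\pm\varepsilon)\Theta$ show that it is the optimal density.

Finally, let $\ell^{(n)}$ be an affine piece of $\Theta_n$ that is active at $x$, and let $w_n$ be given by lemma \ref{heightlem}. Then $\ell^{(n)}\to\ell_x$, and we may assume $w_n\to w\in\partial P$. By lemma \ref{compactlem},
\[
\max\{0,-\Theta(x)\}\leq\lim\Theta_n(w_n)=\ell_x(w)\leq\Theta(w)\leq\ell_x(w).\qedhere
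\]
\end{proof}

\subsection{Contact sets}
As in \cite{Sze08}, we localise $\cL_\Theta$ using the theorem of Cartier--Fell--Meyer \cite{CFM64}. Let $\nu_0,\nu_1$ be finite positive measures on $P$ with $\int f\,d\nu_0\leq\int f\,d\nu_1$ for all continuous convex $f$. The theorem says that $\nu_1=\int\pi_x\,d\nu_0(x)$ for a measurable family of probability measures $\pi_x$ with barycentre $x$. Take $\nu_0=\Theta_+\lambda$ and $\nu_1=\sigma+\Theta_-\lambda$, where $\Theta_\pm$ are the positive and negative parts. Then for bounded Borel $g$,
\begin{equation}\label{localise}
\cL_\Theta(g)=\int\Big(\int g\,d\pi_x-g(x)\Big)\,d\nu_0(x).
\end{equation}
Taking $g=\Theta$ shows that $\pi_x$ is carried by $K_x$ for $\nu_0$-almost every $x$. Also, any given $(\lambda+\sigma)$-null set is $\pi_x$-null for almost every $x$.

Results like the next one are used in \cite{Don02,WZ11} to reduce stability to functions with a single crease. The difficulty here is that $\Theta$ is not affine and may change sign.

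\begin{prop}\label{extremeprop}
All extreme points of contact sets of $\Theta$ lie on $\partial P$.
\end{prop}
\begin{proof}
By (C3) it suffices to show that there are no exposed points. Let $v$ be one, with $K_\ell=\{v\}$. For small $\varepsilon>0$, the function $g=\max\{0,\Theta-\ell+\varepsilon\}$ is supported near $v$, and $g-\Theta$ is convex. So $-\int\Theta g\,d\lambda=\cL_\Theta(g-\Theta)\geq0$, and hence $\Theta(v)\leq0$. By (C3) again,
\begin{equation}\label{negextreme}
\Theta\leq0\text{ at every extreme point in }P^\circ\text{ of a contact set.}
\end{equation}

Put $\delta=-\Theta(v)\geq0$. Call a supporting function at $v$ \emph{high} if its contact set contains some $w\in\partial P$ with $\Theta(w)\geq\delta$. By proposition \ref{existprop}, the limits in (C2) are high, whereas $\ell$ is not. So we have a contradiction if we show that the high functions form a convex set.

Let $\ell_1\neq\ell_2$ be high, with contact sets $K_1,K_2$ and corresponding points $w_1,w_2$. A strict convex combination of them has contact set $K_1\cap K_2$. We may assume $w_1\neq w_2$. If $v\in[w_1,w_2]$, then concavity gives $\Theta=0$ on this segment, which is impossible by (C1) as $v$ is exposed. So $v,w_1,w_2$ span a triangle $U$. Let $s$ be the affine function with $s(v)=0$ and $s(w_i)=1$. By concavity,
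\begin{equation}\label{lowerU}
\Theta\geq\delta(2s-1)\quad\text{on }U.
\end{equation}

\emph{Case 1: $[w_1,w_2]\subseteq K_1\cup K_2$.} This segment then contains a point $z\in K_1\cap K_2$, and $\Theta(z)\geq\delta$. If $z\in\partial P$ we are done. Otherwise $\Theta(z)>0$. For if not, then $\Theta$ vanishes at $v$, $z$ and $w_1$, and so on the triangle in $K_1$ that they span. By \eqref{negextreme}, the maximum of $\Theta$ on $K_1\cap K_2$ is therefore attained on $\partial P$, and we are done.

\emph{Case 2: $[w_1,w_2]\not\subseteq K_1\cup K_2$.} We show that this cannot happen. Let $\Sigma$ be the closed sector at $v$ spanned by $U$, and let $W=(P\cap\Sigma)\setminus(K_1\cup K_2)$. Then $W\cap U$ has non-empty interior. Let $g=\max\{0,1-s\}$, which is convex and vanishes on $\Sigma\cap\partial P$.

Suppose $\Theta$ is differentiable at $x\in W\cap P^\circ$. Since $P\cap\partial\Sigma\subseteq K_1\cup K_2$, (C1) gives $K_x\subseteq\Sigma$. A point of differentiability in $K_x\cap P^\circ$ cannot lie in $K_i$, as this would give $\ell_x=\ell_i$. Thus $\one_Wg=g$ holds $\pi_x$-almost everywhere, for almost every $x\in W$. By Jensen's inequality, the integrand in \eqref{localise} for $\one_Wg$ is non-negative at such $x$. It is clearly non-negative for $x\notin W$. Hence
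\begin{equation}\label{hat}
\int_{W\cap U}\Theta\,(1-s)\,d\lambda\leq0 .
\end{equation}

Let $\omega(t)$ and $\omega_i(t)$ be the lengths of the slices $\{s=t\}$ of $W\cap U$ and $K_i\cap U$. The $\omega_i$ are concave and non-negative on $[0,1]$, and $\omega(t)=t|w_1-w_2|-\omega_1(t)-\omega_2(t)$. So $\omega(t)/t$ is non-decreasing, and
\[
\int_0^1(2t-1)(1-t)\omega(t)\,dt\geq2\omega(\tfrac12)\int_0^1(2t-1)(1-t)t\,dt=0 .
\]
With \eqref{lowerU} and \eqref{hat}, this shows that $\Theta$ equals $\ell_0=\delta(2s-1)$ on an open set. Therefore $\delta>0$, $\ell_0$ is a supporting function, and $U\subseteq K_{\ell_0}$.

Now let $x\in P^\circ$ be a point of differentiability with $s(x)<0$, so that $\Theta(x)<-\delta$. By proposition \ref{existprop} there is $w\in K_x$ with $\Theta(w)>\delta$, and so with $s(w)>1$. The segment $[x,w]$ then crosses $P\cap\{s=1\}=[w_1,w_2]$, and (C1) gives $x\in K_{\ell_0}$. By continuity, $\Theta$ is affine on $P\cap\{s\leq0\}$. This set contains a segment centred at $v$, so $v$ is not exposed.
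\end{proof}

We call a two-dimensional contact set a \emph{cell}. A \emph{crease} of $\Theta$ is a chord along which $\Theta$ is affine and which misses the interior of every cell. By proposition \ref{extremeprop}, every contact set is either a crease or a polygon whose sides are creases or lie in $\partial P$. So each point of $P^\circ$ lies on a crease or in the interior of a cell. By (C1), two creases do not cross in $P^\circ$. A chord that is a limit of creases is a crease.

\begin{lem}\label{restrictlem}
Let $K$ be a polygon cut out of $P$ by finitely many creases. Then $\sigma|_K\neq0$, and $\Theta|_K$ is the optimal density of $K$. In particular $K$ is balanced for $\Theta$, and $K$ is semistable if and only if $\Theta$ is affine on it.
\end{lem}
\begin{proof}
Let $x\in P^\circ$ be a point of differentiability off a crease $c$. If a segment in $K_x$ starting from $x$ crossed $c$, then (C1) would give $c\subseteq K_x$, and $c$ would meet the interior of the cell $K_x$. So $K_x$ lies on one side of $c$. Since $c$ is $(\lambda+\sigma)$-null, \eqref{localise} gives $\cL_\Theta(\one_Kf)\geq0$ for continuous convex $f$ on $K$, and $\cL_\Theta(\one_K\Theta)=0$. Finally, $\int_K\Theta\,d\sigma=\int_K\Theta^2\,d\lambda>0$.
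\end{proof}

\section{The unstable region}\label{unstable}

We first determine the optimal density of a band, and then deduce theorem \ref{structurethm}. Ruled regions governed by ordinary differential equations also occur in the monopolist's problem, see \cite{MRZ24}.

Let $Q$ be a band, with $\sigma$ supported on the opposite edges $E$ and $F$. Denote the other two edges by $Z_0$ and $Z_1$. Choose affine coordinates in which $d\lambda=dx\,dy$, and in which $E$ and $F$ lie on the positive $x$-axis and $y$-axis. Write $d\sigma=\rho_1dx/12$ on $E$ and $d\sigma=\rho_2dy/12$ on $F$.

Let $c$ be a segment from $(a_1,0)\in E$ to $(0,a_2)\in F$. The affine functions with values $u_1,u_2$ at its ends are
\[
\ell^\gamma=\gamma+p_1x/a_1+p_2y/a_2,\qquad p_i=u_i-\gamma,\quad\gamma\in\mathbb R.
\]
Put
\[
S=u_1+u_2,\quad X_1=\frac{\rho_1}{a_2}-2u_1,\quad X_2=\frac{\rho_2}{a_1}-2u_2,\quad T=X_1+X_2-2S,
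\]
and note that
\begin{equation}\label{positive}
X_1+X_2+2S=\rho_1/a_2+\rho_2/a_1>0 .
\end{equation}
Let $c'\neq c$ be a second such segment, with parameters $a_i(1+\alpha_i)$ where $\alpha_1\alpha_2\geq0$. Let $K$ be the region between $c$ and $c'$, and put $\Delta=\alpha_1+\alpha_2+\alpha_1\alpha_2$. Then $2|K|=a_1a_2|\Delta|$, and $\Delta>0$ exactly when $K$ lies on the side of $c$ away from the origin.

\begin{lem}\label{gaplem}
If $\zeta_K=\ell^\gamma$, then
\begin{equation}\label{gap}
\alpha_iX_i=\Delta(S+p_i\alpha_i),\qquad u_1X_2+u_2X_1-\gamma T=2\Delta p_1p_2 .
\end{equation}
If $K$ is semistable, then $T>0$ and $p_1p_2\geq0$. If moreover $p_1p_2=0$, then $K$ is foliated by segments joining $E$ to $F$ that cut it into parts balanced for $\zeta_K$.
\end{lem}
\begin{proof}
If $\alpha_2=0$, then $K$ is a triangle and lemma \ref{trianglelem} gives $p_1=S=X_1=0$. All the claims follow from that lemma and \eqref{positive}. The case $\alpha_1=0$ is symmetric.

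Otherwise label the vertices of $K$ so that $c=[v_4,v_1]$ and $v_1,v_2\in E$. Then $z=(u_1,\,u_1+p_1\alpha_1,\,u_2+p_2\alpha_2,\,u_2)$. The equations \eqref{system} at $v_1$ and $v_4$ are the first part of \eqref{gap}. The difference of the equations at $v_1$ and $v_2$ is
\[
2\gamma\alpha_1\alpha_2+\Delta(p_1\alpha_1+p_2\alpha_2)=0 .
\]
Substituting for the $X_i$, and using this relation and $S=2\gamma+p_1+p_2$, we find
\[
2\gamma S+p_1X_2+p_2X_1=2\Delta p_1p_2,\qquad X_1X_2-S(X_1+X_2)=\Delta^2p_1p_2 .
\]
The first of these is the second part of \eqref{gap}.

For $K$ we have $D_2=S+p_1\alpha_1$, $D_1=S+p_2\alpha_2$ and $6N_2=|K|p_1p_2\alpha_1\alpha_2$. If $K$ is semistable, theorem \ref{quadthm} therefore gives $X_1,X_2>0$ and $p_1p_2\geq0$. Then $S\leq X_1X_2/(X_1+X_2)<\min\{X_1,X_2\}$, so $T>0$. If $p_1p_2=0$, then the quartic $A$ of $K$ vanishes identically. By \eqref{ibp} and lemma \ref{balancedlem}, the coordinate segments joining $E$ to $F$ are as required.
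\end{proof}

\begin{prop}\label{bandprop}
The optimal density $\Theta$ of a band $Q$ is real analytic in $Q^\circ$ and has no cells. Its creases foliate $Q^\circ$ and join the relative interiors of $E$ and $F$. As functions of $s=\log(a_1a_2)$, their parameters $a_i$ and the values $u_i$ of $\Theta$ at their ends satisfy
\begin{equation}\label{ode}
\frac{da_i}{ds}=\theta_ia_i,\qquad\frac{du_i}{ds}=\theta_i(u_i-\gamma),
\end{equation}
where $(\theta_1,\theta_2)=(X_2,X_1)/(X_1+X_2)$ and $\gamma=(u_1X_2+u_2X_1)/T$.
\end{prop}
\begin{proof}
By corollary \ref{oppcor}, $\Theta$ is not affine.

\emph{Step 1: every crease joins $E$ to $F$.} Suppose a crease $c$ ends at a point $z$ in the relative interior of, say, $Z_0$. If its other end is on $E$, then it cuts off a triangle $U$, and $\Theta=\zeta_U$ on $U$ by lemmas \ref{trianglelem} and \ref{restrictlem}. The function $\zeta_U$ equals a constant $u>0$ along $E$ and equals $-u$ at $z$. So $\Theta\leq\zeta_U\leq u$ on $Q$, while $\Theta\leq\zeta_U<-u$ at the vertex $Z_0\cap F$. This contradicts proposition \ref{existprop}. The same holds with $F$ in place of $E$.

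So $c$ joins the relative interiors of $Z_0$ and $Z_1$. Any other crease inside either half of $Q$ must then be of the same type, and together with $c$ it would bound a polygon with $\sigma=0$. This contradicts lemma \ref{restrictlem}. Hence both halves are cells, and so are semistable. Each has its measure on a single edge, so corollary \ref{oppcor} shows that $c$ is parallel to both $E$ and $F$. This is impossible.

Thus the creases, together with $Z_0$ and $Z_1$, form a closed ordered family of segments, and the cells are the regions between consecutive members.

\emph{Step 2: limits from one side.} Let $c$ be a chord joining $E$ to $F$ along which $\Theta$ is affine. The supporting functions along $c$ are the $\ell^\gamma$ with $\gamma$ in an interval $[\gamma_-,\gamma_+]$. The smallest is $\ell^{\gamma_+}$ on the side away from the origin, and $\ell^{\gamma_-}$ on the other side. Suppose that other such chords $c_n$ tend to $c$ from one side, and that the regions $K_n$ between $c$ and $c_n$ are balanced for $\Theta$. Let $\ell=\ell^{\gamma_\pm}$ belong to that side, and let $\varepsilon_n=|\alpha_1|+|\alpha_2|$.

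Let $\ell_n$ be a supporting function along $c_n$. Every limit of the $\ell_n$ is a supporting function along $c$. Since $\ell-\ell_n$ is non-positive on $c$ and non-negative on $c_n$, the limit can only be $\ell$. For the same reason, $\ell-\Theta=\ell-\ell_n=o(\varepsilon_n)$ at the ends of $c_n$. By convexity,
\begin{equation}\label{smallo}
0\leq\ell-\Theta\leq o(\varepsilon_n)\quad\text{on }K_n .
\end{equation}
As $\zeta_{K_n}$ is the $L^2$-projection of $\Theta$, the bound \eqref{supbound} gives $\max_{K_n}|\zeta_{K_n}-\ell|=o(\varepsilon_n)$. The region $K_n$ contains a disc of radius comparable to $\varepsilon_n$, so $\zeta_{K_n}\to\ell$.

Pass to a subsequence on which $\alpha_i/(\alpha_1+\alpha_2)\to\theta_i$, so that $\theta_i\geq0$ and $\theta_1+\theta_2=1$. In the limit, \eqref{gap} becomes
\begin{equation}\label{limit}
\theta_1X_1=\theta_2X_2=S,\qquad\gamma_\pm T=u_1X_2+u_2X_1 .
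\end{equation}
By \eqref{positive}, either the $\theta_i$ and $X_i$ are all positive, or, up to symmetry, $\theta_2=X_1=S=0$ and $X_2>0$. In both cases $X_1+X_2>0$, $T=\theta_2X_1+\theta_1X_2>0$, and $(\theta_1,\theta_2)=(X_2,X_1)/(X_1+X_2)$. In particular, the $\theta_i$ do not depend on the subsequence.

\emph{Step 3: filling in the cells.} Each side of a crease either borders a cell, which is semistable, or is approached by creases. By lemma \ref{gaplem} in the first case and \eqref{limit} in the second, we have $T>0$ and
\[
\gamma_+T\leq u_1X_2+u_2X_1\leq\gamma_-T .
\]
Since $\gamma_-\leq\gamma_+$, equality holds throughout. As $\Theta$ is not affine, every cell borders a crease, and so has $p_1p_2=0$ by \eqref{gap}. Add to our family the segments that lemma \ref{gaplem} provides in each cell. We obtain a foliation of $Q$ by segments on which $\Theta$ is affine, any two of which bound a region balanced for $\Theta$.

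\emph{Step 4: analyticity.} The leaves are parameterised continuously by $s$, and step 2 applies to both sides of each leaf other than $Z_0,Z_1$. So $\Theta$ is differentiable along these leaves, with supporting function $\ell^\gamma$ for $\gamma$ as in the statement. By \eqref{smallo} and \eqref{limit}, the $a_i$ and $u_i$ are differentiable in $s$ and satisfy \eqref{ode}. This system is real analytic where $X_1+X_2>0$ and $T>0$, so the $a_i$, $u_i$ and $\gamma$ are real analytic in $s$. The map $(s,t)\mapsto((1-t)a_1,ta_2)$ has Jacobian $a_1a_2((1-t)\theta_1+t\theta_2)>0$ for $0<t<1$. In these coordinates $\Theta=(1-t)u_1+tu_2$, so $\Theta$ is real analytic in $Q^\circ$.

As $\Theta$ is not affine, it has no cells, and all interior leaves are creases. Two leaves with a common end would bound a triangle, on which $\Theta$ would be affine. So the interior leaves end in the relative interiors of $E$ and $F$.
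\end{proof}

We now return to an arbitrary weighted polygon.

\begin{lem}\label{threelem}
If at least three creases join the edges $E$ and $F$ of $P$, then the closed convex hull of all creases joining them is a band, cut out of $P$ by creases.
\end{lem}
\begin{proof}
If $E$ and $F$ were adjacent, each such crease would cut off a triangle on which $\Theta$ is affine, so there would be at most one. Thus $E$ and $F$ are disjoint. The creases joining them are ordered, and have two extreme limiting positions. Each of these is a crease or an edge $Z$ of $P$. In the second case $\sigma(Z)=0$, because the region $K'$ between $Z$ and a nearby crease satisfies $\sigma(Z)\leq\sigma(K')=\int_{K'}\Theta\,d\lambda$, and $|K'|$ is arbitrarily small.

The region $K$ between the two extreme positions is thus a triangle or a quadrilateral, with measure supported on $E\cup F$. A crease passes through its interior, so it is not semistable, by lemma \ref{restrictlem}. By lemma \ref{trianglelem} and corollary \ref{oppcor}, it is a band.
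\end{proof}

\begin{proof}[Proof of theorem \ref{structurethm}]
Consider the finitely many bands given by lemma \ref{threelem}. By lemma \ref{restrictlem}, proposition \ref{bandprop} describes $\Theta$ on each of them. A crease meeting the interior of such a band is one of its leaves, so it ends in the relative interiors of the corresponding edges. Hence different bands have disjoint interiors.

Cut $P$ along all creases that do not meet the interior of one of these bands. At most two of them join any given pair of edges. A resulting piece that is not one of the bands has no crease through its interior. So it is a cell, and is semistable by lemma \ref{restrictlem}. The last claim is proposition \ref{bandprop}.
\end{proof}

\section{Relation to Donaldson's conjecture}\label{conjecture}

It remains to show that bands occur when all weights are positive. The point is that, by lemma \ref{threelem}, three creases suffice to detect one.

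\begin{prop}\label{persistprop}
Let $(Q,\sigma)$ be a band with measure supported on $E$ and $F$. Let $(P_n,\sigma_n)$ be weighted polygons with $P_n\to Q$ and $\sigma_n\to\sigma$ weakly, having edges $E^n\to E$ and $F^n\to F$. Then for large $n$ the decomposition of $P_n$ contains a band.
\end{prop}
\begin{proof}
Let $\Theta_n$ and $\Theta$ be the optimal densities. From $\|\Theta_n\|^2_{L^2}=\int\Theta_n\,d\sigma_n$, \eqref{supbound} and proposition \ref{existprop}, the $\Theta_n$ are uniformly bounded. Let $h$ be any limit as in lemma \ref{compactlem}. Then $\cL_h(f)\geq0$ for all piecewise linear convex $f$, and so for all continuous convex $f$. In particular $\cL_h(h)\leq0$. On the other hand,
\[
\int h^2\,d\lambda=\lim\int\Theta_n^2\,d\lambda=\lim\int\Theta_n\,d\sigma_n\leq\int h\,d\sigma .
\]
So $h=\Theta$, and $\Theta_n\to\Theta$ locally uniformly on $Q^\circ$.

Fix $x\in Q^\circ$. Since $\Theta$ is not affine near $x$, there are creases $c_n$ of $\Theta_n$ whose distance to $x$ tends to zero. Any limit of the $c_n$ is a chord through $x$ along which $\Theta$ is affine. As $\Theta$ has no cells, this chord is the leaf through $x$, which ends in the relative interiors of $E$ and $F$. So $c_n$ joins $E^n$ to $F^n$ for large $n$. Apply this to points on three different leaves, and use lemma \ref{threelem}.
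\end{proof}

\begin{proof}[Proof of theorem \ref{counterthm}]
Suppose a weighted polygon has a finite subdivision into semistable polygons whose extremal affine functions form a concave function $h$. Summing over the pieces shows that $h$ is the optimal density. So it suffices to find polygons whose decomposition contains a band.

A quadrilateral that is not a parallelogram has two opposite edges that are not parallel, and a measure supported on one of them makes it a band. By proposition \ref{persistprop}, all sufficiently nearby weights have the required property.

For the smooth examples, let $Q$ have vertices $(3,0)$, $(6,0)$, $(0,2)$, $(0,1)$. Let $\sigma$ be length on the two edges lying on the axes, and zero on the others. Then $V=9/2$, $(\tau_1,\dots,\tau_4)=(3,6,6,3)$ and
\[
\frac{m_3}{m_1}=\frac13<\frac49=\frac{\tau_3\tau_4}{2V^2},
\]
so $Q$ is a band. Let $Q_n$ have vertices $(3+\frac1n,0)$, $(6+\frac2n,0)$, $(0,2)$, $(0,1)$. Its two slanted edges have primitive direction $(3n+1,-n)$ and lattice lengths $1/n$ and $2/n$. So the lattice length measure on $\partial Q_n$ tends to $\sigma$.

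By toric resolution of singularities, there is a Delzant lattice polygon $R_n$ whose normal fan refines that of $Q_n$. For rational $\varepsilon_n>0$, the Minkowski sum $P_n=Q_n+\varepsilon_nR_n$ has the same normal fan as $R_n$, so it is Delzant with rational vertices. Lattice lengths of edges add under Minkowski sums. If $\varepsilon_n\to0$ fast enough, the $P_n$ with their canonical measures therefore satisfy the hypotheses of proposition \ref{persistprop}. So for large $n$, the optimal density of $P_n$ is not piecewise linear.

A suitable multiple $kP_n$ is a Delzant lattice polygon, and so defines a smooth polarised toric surface. Its optimal density is $k^{-1}\Theta_n(\cdot/k)$, which is not piecewise linear either.
\end{proof}

Finally, the definition and uniqueness of the optimal density carry over to polytopes of any dimension. By Fubini's theorem, the optimal density of $P\times[0,1]$ with the canonical measure is $\Theta+2$. This gives the higher dimensional examples mentioned in the introduction.

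\end{document}
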